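\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.5cm,right=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\nrm}[1]{\left\Vert #1\right\Vert}
\newcommand{\ang}[1]{\langle #1\rangle}

\title[Optimal corner-type smoothing]{The optimal smoothing exponent for corner-type bilinear averages along degenerate curves}
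\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\subjclass[2020]{42B15, 42B20}
\keywords{Smoothing inequality, corner-type average, fold singularity, sharp exponent}

\begin{abstract}
Hsu and Lin determined the real analytic plane curves $\gamma$ for which the corner-type average satisfies
\[
\nrm{\cA_{\gamma,\rho}(f_1,f_2)}_{L^1}\lesssim \nrm{f_1}_{H^{(-\varepsilon,0)}}\nrm{f_2}_{H^{(0,-\varepsilon)}}
\]
for some $\varepsilon>0$. We determine how large $\varepsilon$ can be when the curve is degenerate. To any smooth curve we attach an explicit height $h\in[5,\infty]$, built from the torsion of the space curve $(\gamma_1,\gamma_2,\log|\gamma_2'/\gamma_1'|)$. If $h>6$, the inequality holds if and only if $\varepsilon\le 1/(2h)$. If $h\le6$, it holds for $\varepsilon<1/12$ and fails for $\varepsilon>1/(2h)$. For nondegenerate curves the previous range was $\varepsilon<1/40$.

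As a consequence, the characterization of Hsu and Lin extends to all $C^\infty$ curves, in terms of order of contact. We show that this extension is false in $C^k$ for every finite $k$.
\end{abstract}
\maketitle

\section{Introduction}
Let $I\subseteq\R$ be an open interval, $\gamma=(\gamma_1,\gamma_2):I\to\R^2$ a curve and $\rho\in C^1_c(I)$. The associated corner-type average is
\[
\cA_{\gamma,\rho}(f_1,f_2)(x,y):=\int f_1(x+\gamma_1(t),y)\,f_2(x,y+\gamma_2(t))\,\rho(t)\,dt .
\]
Write $\ang{z}:=(1+z^2)^{1/2}$ and $\nrm{f}_{H^{(s_1,s_2)}}:=\|\ang{\xi}^{s_1}\ang{\eta}^{s_2}\widehat f(\xi,\eta)\|_{L^2}$. Our subject is the Sobolev smoothing inequality
\begin{equation}\label{eq_smooth}
\nrm{\cA_{\gamma,\rho}(f_1,f_2)}_{L^1}\le C\nrm{f_1}_{H^{(-\varepsilon,0)}}\nrm{f_2}_{H^{(0,-\varepsilon)}},\qquad f_1,f_2\in L^2(\R^2).
\end{equation}
Put $E_A(x):=(e^{Ax}-1)/A$ and $E_0(x):=x$. For real analytic $\gamma$ and nontrivial $\rho\ge0$ in $C^2_c(I)$, Hsu and Lin \cite[Theorem 1.1]{HL} proved that \eqref{eq_smooth} holds for some $\varepsilon>0$ exactly when $\gamma$ lies in no \emph{exceptional curve}
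\begin{equation}\label{eq_exc}
F(x,y):=aE_A(x)+bE_B(y)-c=0,\qquad a,b,c,A,B\in\R,\quad (a,b)\ne(0,0).
\end{equation}
This leaves the quantitative question: \emph{for which $\varepsilon$ does \eqref{eq_smooth} hold?} The answer involves the following invariant.

\begin{definition}[Height]\label{def_height}
Let $\gamma$ be $C^\infty$ and $t_0\in I$. Let $\ord$ denote the order of the formal Taylor or Laurent series at $t_0$, with $\ord=\infty$ for flat functions. If $\gamma_1'$ or $\gamma_2'$ is flat at $t_0$, set $h(t_0):=\infty$. Otherwise set
\[
\vartheta:=\log\Big|\frac{\gamma_2'}{\gamma_1'}\Big|,\qquad
\cW:=\det\begin{pmatrix}\gamma_1'&\gamma_2'&\vartheta'\\ \gamma_1''&\gamma_2''&\vartheta''\\ \gamma_1'''&\gamma_2'''&\vartheta'''\end{pmatrix},\qquad
h(t_0):=5+\ord\cW-\tfrac12\ord(\gamma_1'\gamma_2').
\]
For $\rho\not\equiv0$, the height of the pair $(\gamma,\rho)$ is $h:=\sup_{t\in\supp\rho}h(t)$.
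\end{definition}

If $h(t_0)<\infty$, then $h(t)=5$ on a punctured neighborhood of $t_0$. Hence the supremum is attained, and $h\ge5$.

\begin{theorem}\label{thm_main}
Let $\gamma:I\to\R^2$ be $C^\infty$, let $\rho\in C^1_c(I)$ be nonzero, and let $\varepsilon>0$.
\begin{enumerate}
\item[(a)] If $\varepsilon<\frac1{12}$ and $\varepsilon\le\frac1{2h}$, then \eqref{eq_smooth} holds.
\item[(b)] If $\rho\ge0$, $\rho(t_0)>0$ and $\varepsilon>\frac1{2h(t_0)}$, then \eqref{eq_smooth} fails.
\end{enumerate}
\end{theorem}

\begin{corollary}[The optimal exponent]\label{cor_sharp}
Suppose that $\rho\ge0$ and that $h$ is attained at a point where $\rho>0$. If $h>6$, then \eqref{eq_smooth} holds if and only if $\varepsilon\le 1/(2h)$. If $h=6$, the supremum of the admissible $\varepsilon$ is $1/12$.
\end{corollary}

\begin{remark}[Examples]
The height treats three kinds of degeneracy at once. Let $\rho\ge0$ be supported near $0$, with $\rho(0)>0$.
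\begin{center}
\begin{tabular}{llll}
degeneracy at $0$ & $\gamma(t)$ & $h(0)$ & \eqref{eq_smooth} holds iff\\ \hline
tangency to an axis & $(t^a,t^b)$, $a\neq b$, $a+b\ge13$ & $(a+b)/2$ & $\varepsilon\le 1/(a+b)$\\
vanishing curvature & $(t,t+t^m)$, $m\ge4$ & $2m-1$ & $\varepsilon\le1/(4m-2)$\\
contact with \eqref{eq_exc} & $(t,e^t+t^k)$, $k\ge6$ & $k+1$ & $\varepsilon\le1/(2k+2)$
\end{tabular}
\end{center}
Where $\gamma_1'\gamma_2'\,(\gamma'\wedge\gamma'')\ne0$, the characteristic curve $\chi=\gamma'/\vartheta'$ of \cite{HL} satisfies $\chi'\wedge\chi''=\cW/(\vartheta')^3$. At such a point $h(t_0)-5$ is therefore the order of vanishing of $\chi'\wedge\chi''$.
\end{remark}

\begin{remark}[What is not proved]
For $h=5$ and $h=11/2$, \textbf{Theorem \ref{thm_main}} only places the optimal exponent in $[\frac1{12},\frac1{2h}]$. This includes the everywhere nondegenerate curves. For $h=6$ it does not decide the endpoint. We expect $1/(2h)$ to be the optimal exponent in all cases.
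\end{remark}

Our second theorem settles how far the qualitative characterization extends beyond analytic curves.

\begin{theorem}\label{thm_reg}
\begin{enumerate}
\item[(a)] Let $\gamma$ be $C^\infty$. Every $\rho\in C^1_c(I)$ admits an $\varepsilon>0$ for which \eqref{eq_smooth} holds if and only if there is no $F$ as in \eqref{eq_exc} such that $F\circ\gamma$ is flat at a point of $I$.
\item[(b)] For every $k\ge2$ there is a $C^k$ curve $\gamma(t)=(t,g(t))$, $t\in\R$, with $g',g''>0$ and the following properties. For no $t_0$ and no $F$ as in \eqref{eq_exc} is $F(\gamma(t))=O(|t-t_0|^{4k+5})$. Nevertheless \eqref{eq_smooth} fails for all $\varepsilon>0$ and all $\rho\ge\1_{[0,1]}$.
\end{enumerate}
\end{theorem}

For analytic curves, part (a) is the criterion of \cite{HL}. For smooth curves it dispenses with the injectivity of the Gauss map and the finiteness condition $\Xi_\Gamma<\infty$ assumed there.

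Smoothing inequalities for corner-type averages originate with Christ, Durcik and Roos \cite{CDR}, who treated the parabola. Chen and Guo \cite{CG} treated further polynomial curves, and Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW} any number of polynomials of distinct degrees. See \cite{BK,DFR} for recent applications. Explicit rates are known for nondegenerate curves. For inputs of frequency $\Lambda$, Gaitan and Lie \cite[Proposition 11.1]{GL} obtained the decay $\Lambda^{-1/75}$ for the parabola. Hsu and Lin \cite{HL} obtained $\Lambda^{-1/20}$ up to a logarithm, which gives $\varepsilon<1/40$. For degenerate curves they obtain a positive exponent by excising a neighborhood of the degenerate points. Sharp rates in terms of orders of vanishing are known for oscillatory integral operators \cite{PS} and for trilinear oscillatory integrals of convolution type \cite{Xi}, but we know of no published sharp rate for \eqref{eq_smooth}.

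\subsection{Decay estimates and smoothing inequalities}
The sharp exponent comes from a decay estimate with the correct dependence on the curvature and on $\cW$.

\begin{definition}[Regular graphs]\label{def_reg}
Fix a compact interval $J$ and a compact interval $J'$ in its interior. A function $\varphi$ on $J$ has \emph{exact size} $M$ if $|\varphi|\gtrsim M$ and $|\varphi^{(n)}|\lesssim_n M$ for all $n\ge0$. For $0<\kappa\le1$ and $\omega>0$, the graph $\gamma(t)=(t,g(t))$, $t\in J$, is \emph{$(\kappa,\omega)$-regular} if $|g|\lesssim1$ and $g'$, $g''$, $\cW$ have exact sizes $1$, $\kappa$, $\omega$.
\end{definition}

For such a graph, $\vartheta'=g''/g'$ has exact size $\kappa$ and $\cW=g''\vartheta'''-g'''\vartheta''$. Therefore
\begin{equation}\label{eq_q}
q:=\frac{\vartheta''}{g''}=O(1),\qquad q'=\frac{\cW}{(g'')^2}\ \text{ has exact size }\ \nu:=\frac{\omega}{\kappa^2}\lesssim1 .
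\end{equation}

\begin{theorem}\label{thm_decay}
Let $\gamma$ be a $(\kappa,\omega)$-regular graph, let $\rho\in C^1$ be supported in $J'$, and let $0<\sigma<1/6$. Suppose that $\widehat{f_1}$ is supported in $\{|\xi|\ge\Lambda\}$ or that $\widehat{f_2}$ is supported in $\{|\eta|\ge\Lambda\}$. Then, uniformly in $\kappa$, $\omega$ and $\Lambda$,
\[
\nrm{\cA_{\gamma,\rho}(f_1,f_2)}_{L^1}\lesssim_\sigma(1+\omega\Lambda)^{-\sigma}\nrm{\rho}_{C^1}\nrm{f_1}_{L^2}\nrm{f_2}_{L^2}.
\]
\end{theorem}

We bound the $L^1$ norm by $|\Sigma|^{1/2}$ times the $L^2$ norm, where $\Sigma$ is the support of the output. If the fibers of $f_1$ and $f_2$ concentrate on short intervals, the $L^2$ estimate loses a factor $D$, but $|\Sigma|$ gains the same factor.

The identity for the $L^2$ norm is the one used in \cite{HL} and, over finite fields, in \cite{HLY}. We estimate it through oscillatory integral operators with folds. The bound for $|\Sigma|$ is a high--low argument in the spirit of \cite{GSW}. Our classification of the inputs is a multiscale relative of the sparse--uniform dichotomy of \cite{GL}. The counterexamples use the exponential modulations of \cite{CZ,HL}, cut down to thin slabs analogous to the Carnot--Carath\'eodory balls of \cite{TW}.

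We write $e(z):=e^{2\pi iz}$. The trivial bound $\nrm{\cA_{\gamma,\rho}(f_1,f_2)}_{L^1}\le\nrm{\rho}_{L^1}\nrm{f_1}_{L^2}\nrm{f_2}_{L^2}$ is used without comment.

\section{Decay estimate for Fourier integral operators}\label{sec_decay}
In this section $\gamma$ is a $(\kappa,\omega)$-regular graph. Set
\[
\lambda:=\kappa\Lambda,\qquad L:=\omega\Lambda=\lambda\kappa\nu .
\]
We may assume that $L$ is large. Note that $\lambda\gtrsim L$. Fix a small constant $c>0$, a smooth $\phi$ with $\1_{[-1,1]}\le\phi\le\1_{[-2,2]}$, and a smooth $\rho$ supported in $J'$. For $\max(|\xi_0|,|\eta_0|)\sim\Lambda$, define
\[
m(\xi,\eta):=\phi\Big(\frac{\xi-\xi_0}{c\lambda}\Big)\phi\Big(\frac{\eta-\eta_0}{c\lambda}\Big)\int e(\xi t+\eta g(t))\rho(t)\,dt,
\]
\[
\cT(f_1,f_2)(x,y):=\iint F_1(\xi,y)F_2(x,\eta)\,m(\xi,\eta)\,e(x\xi+y\eta)\,d\xi\, d\eta .
\]
Here $F_j$ is the Fourier transform of $f_j$ in the $j$-th variable. Thus $\cT(f_1,f_2)=\cA_{\gamma,\rho}(P_1f_1,P_2f_2)$, where $P_j$ is convolution in the $j$-th variable with a modulated, $L^1$-normalized Schwartz function at scale $1/\lambda$. Put
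\[
n(\xi_0,\eta_0):=\lambda^{-1}\min_{t\in J'}|\xi_0+\eta_0g'(t)|,
\]
and call $(\xi_0,\eta_0)$ \emph{stationary} if $n(\xi_0,\eta_0)\le4c(1+\sup|g'|)$.

The concentration of the fibers at scale $\delta$ is measured by $\cE(\delta):=\cE_1(\delta)\cE_2(\delta)$, where
\begin{align*}
\cE_1(\delta)^2&:=\iiint|f_1(x+s,y)f_1(x,y)|^2\ang{s/\delta}^{-2}\,ds\,dx\,dy,\\
\cE_2(\delta)^2&:=\iiint|f_2(x,y+s)f_2(x,y)|^2\ang{s/\delta}^{-2}\,ds\,dx\,dy .
\end{align*}

\begin{proposition}[$L^2$ estimate]\label{prop_L2}
Let $(\xi_0,\eta_0)$ be stationary and $\underline\delta\ge1/\lambda$. For bounded $f_1,f_2$ of compact support,
\[
\nrm{\cT(f_1,f_2)}_{L^2}^2\lesssim\cE(\underline\delta)+\sum_{\delta=2^i\underline\delta,\ i\ge1}\Big(\frac{\kappa}{L\delta}\Big)^{1/3}\cE(\delta).
\]
\end{proposition}

\begin{proposition}[Incidence estimate]\label{prop_inc}
Let $R\ge2$, $k\ge0$ and $\delta_i:=\kappa R^{-i}$. Let $w_1,w_2\ge0$ be supported in $\R\times Y$ and $X\times\R$, respectively. Suppose that $w_j\lesssim\mu_{j,k}/\delta_k$. Suppose also that each fiber $w_1(\cdot,y)$ and $w_2(x,\cdot)$ has integral $O(1)$, and integral $O(\mu_{j,i})$ over every interval of length $\delta_i$, for $0\le i\le k$. Then
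\[
\int_J\iint w_1(x+t,y)\,w_2(x,y+g(t))\,dx\,dy\,dt\lesssim_k\frac{(R|X||Y|)^{1/2}}{\kappa}\max_{0\le i\le k}\big(R^i\mu_{1,i}\mu_{2,i}\big)^{1/2}.
\]
\end{proposition}

We first deduce \textbf{Theorem \ref{thm_decay}} from these two propositions.

\subsection{Proof of Theorem \ref{thm_decay}}

\subsubsection{Reduction to a stationary square}
Write a $C^1$ weight as $\rho(t)=\rho_0(t)\int\widehat\rho(p)e(pt)\,dp$, where $\rho_0$ is a fixed smooth cutoff equal to $1$ on $J'$. The factor $e(pt)$ can be absorbed by modulating $f_1$. For $|p|\le\Lambda/2$ this preserves the support hypothesis, with $\Lambda/2$ in place of $\Lambda$. Moreover $\nrm{\widehat\rho}_{L^1}\lesssim\nrm{\rho}_{C^1}$ and $\int_{|p|>\Lambda/2}|\widehat\rho|\lesssim\Lambda^{-1/2}\nrm{\rho}_{C^1}$. After enlarging $J'$ slightly, we may thus take $\rho$ to be a fixed smooth function.

By a dyadic decomposition, we may assume that $\Lambda\le\max(|\xi|,|\eta|)\le2\Lambda$ whenever $\xi$ is a frequency of $f_1$ in the first variable and $\eta$ is a frequency of $f_2$ in the second. Cut both frequency axes into intervals of length $c\lambda$, with centers $\xi_0$ and $\eta_0$. This splits $f_1$ and $f_2$ orthogonally, and each pair of pieces is acted on by an operator $\cT$.

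Since $|g'|\sim1$ and $g'$ varies by $O(\kappa)$, for given $\xi_0$ and $\lfloor n(\xi_0,\eta_0)\rfloor$ there are $O(1)$ possible $\eta_0$, and vice versa. In the non-stationary case, the phase $\xi t+\eta g(t)$ has first derivative $\gtrsim n\lambda$ in absolute value and higher derivatives $O(\lambda)$. Integration by parts shows that the $L^2\times L^2\to L^1$ norm of $\cT$ is at most
\[
\nrm{\widehat m}_{L^1}\lesssim\nrm{m}_{H^2}\lesssim\lambda^{-1}(1+n)^{-2}.
\]
By Schur's test, it remains to prove for stationary $(\xi_0,\eta_0)$ and all $f_1,f_2\in L^2$ that
\begin{equation}\label{eq_goal}
\nrm{\cT(f_1,f_2)}_{L^1}\lesssim L^{-\sigma}\nrm{f_1}_{L^2}\nrm{f_2}_{L^2}.
\end{equation}

\subsubsection{Normalization of the fibers}
Fix a large integer $K$. Let $R$ be a power of $2$ with $R\sim L^{2/(3K)}$, and put $\delta_i:=\kappa R^{-i}$ for $0\le i\le K$. Then $\delta_K\sim\kappa L^{-2/3}$ and $\lambda\delta_K\gtrsim L^{1/3}$. Let $\cT'$ be obtained from $\cT$ by truncating the kernels of $P_1,P_2$ to $[-\delta_K,\delta_K]$. Then
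\begin{equation}\label{eq_trunc}
\nrm{(\cT-\cT')(f_1,f_2)}_{L^1}\lesssim L^{-1}\nrm{f_1}_{L^2}\nrm{f_2}_{L^2},
\end{equation}
so it suffices to prove \eqref{eq_goal} for $\cT'$. This operator is local at unit scale. By the Cauchy--Schwarz inequality and density, we may assume that $f_1,f_2$ are bounded and supported in unit squares.

We claim the following. If $f_1,f_2$ are supported in $\R\times Y$ and $X\times\R$ with $|X|,|Y|\le1$, and all fibers $f_1(\cdot,y)$, $f_2(x,\cdot)$ have $L^2$ norm at most $1$, then
\begin{equation}\label{eq_restricted}
\nrm{\cT'(f_1,f_2)}_{L^1}\lesssim(\log L)^{2K+2}R^{1/2}L^{-1/6}(|X||Y|)^{1/2}.
\end{equation}
To see that this suffices, normalize $\nrm{f_j}_{L^2}=1$. Split $f_1$ into the part where $\nrm{f_1(\cdot,y)}_{L^2}\le1$, indexed by $i=0$, and the parts where this norm is in $(2^{i-1},2^i]$, for $i\ge1$. The corresponding sets $Y_i$ have measure $O(4^{-i})$. Split $f_2$ likewise, with sets $X_{i'}$.

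By \eqref{eq_restricted}, each pair $(i,i')$ contributes $O((\log L)^{2K+2}R^{1/2}L^{-1/6})$. It also contributes $O(2^{-i-i'})$, because its output is $O(2^{i+i'})$ and is supported in $X_{i'}\times Y_i$. Summing the smaller of the two bounds gives \eqref{eq_goal}, provided $K$ is large in terms of $\sigma$.

\subsubsection{Proof of \eqref{eq_restricted}}
A \emph{$\delta_i$-interval} is an interval of the form $[l\delta_i,(l+1)\delta_i)$, $l\in\mathbb Z$. These grids are nested. For $(x,y)\in\R^2$ and $0\le i\le K$, let $U$ be the $\delta_i$-interval containing $x$. Let $\mu_{1,i}(x,y)$ be the least power of $2$ that is at least
\[
\max\Big(L^{-1},\int_U|f_1(x',y)|^2dx'\Big).
\]
Split $f_1$ into $O((\log L)^{K+1})$ pieces, on each of which all the $\mu_{1,i}$ are constant. Do the same for $f_2$ in the second variable. Fix one piece $\tilde f_1$ of $f_1$ and one piece $\tilde f_2$ of $f_2$, and put
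\[
D:=\max\Big(1,\ \max_{0\le i\le K}\big(R^i\mu_{1,i}\mu_{2,i}\big)^{1/2}\Big).
\]

We first bound the $L^2$ norm. On any interval of length $\delta_i$, a fiber of $|\tilde f_j|^2$ has integral at most $2\mu_{j,i}$. So for the pair $(\tilde f_1,\tilde f_2)$ we have $\cE(\delta_i)\lesssim DR^{-i/2}(|X||Y|)^{1/2}$. We also have $\cE(\delta)\le(|X||Y|)^{1/2}$ for all $\delta$. Since $\cE$ is increasing,
\[
\cE(\delta)\lesssim D\,(R|X||Y|)^{1/2}\min(1,\delta/\kappa)^{1/2},\qquad\delta\ge\delta_K .
\]
Apply \textbf{Proposition \ref{prop_L2}} with $\underline\delta=\delta_K$. The sum converges geometrically on both sides of $\delta=\kappa$, and $(\delta_K/\kappa)^{1/2}\sim L^{-1/3}$. Hence
\begin{equation}\label{eq_L2piece}
\|\cT(\tilde f_1,\tilde f_2)\|_{L^2}^2\lesssim D\,(R|X||Y|)^{1/2}L^{-1/3}.
\end{equation}

Next we show that the set $\Sigma:=\{\cT'(\tilde f_1,\tilde f_2)\ne0\}$ satisfies
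\begin{equation}\label{eq_support}
|\Sigma|\lesssim D^{-1}(R|X||Y|)^{1/2}.
\end{equation}
If $D=1$, this follows from $\Sigma\subseteq X\times Y$. Otherwise $D^2=R^k\mu_{1,k}\mu_{2,k}>1$ for some $k$. Since $R^k\lesssim L^{2/3}$ and $\mu_{j,k}\le1$, both $\mu_{1,k}$ and $\mu_{2,k}$ exceed $2/L$.

For $y\in Y$, let $U_y$ be the union of the $\delta_k$-intervals on which $\tilde f_1(\cdot,y)$ is not zero almost everywhere. Each of them carries at least $\mu_{1,k}/2$ of the integral of $|f_1(\cdot,y)|^2$. For $i\le k$, each lies in a $\delta_i$-interval that carries at most $\mu_{1,i}$ of this integral. Thus, for a large constant $C$, the function
\[
w_1(x,y):=\frac{\mu_{1,k}}{\delta_k}\,\1\{\operatorname{dist}(x,U_y)\le C\delta_k\}
\]
and its analogue $w_2$ satisfy the hypotheses of \textbf{Proposition \ref{prop_inc}}.

Let $(x,y)\in\Sigma$. For some $t\in J'$, the point $x+t$ is within $\delta_K\le\delta_k$ of $U_y$, and the analogous statement holds for $y+g(t)$. So both $w_1(x+t,y)$ and $w_2(x,y+g(t))$ are nonzero for all $t$ in a subinterval of $J$ of length $\gtrsim\delta_k$. Hence
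\[
\int_Jw_1(x+t,y)\,w_2(x,y+g(t))\,dt\gtrsim\frac{\mu_{1,k}\mu_{2,k}}{\delta_k}=\frac{D^2}{\kappa}.
\]
Integrating over $\Sigma$ and applying \textbf{Proposition \ref{prop_inc}} gives \eqref{eq_support}.

Finally, by \eqref{eq_trunc}, \eqref{eq_L2piece} and \eqref{eq_support},
\[
\|\cT'(\tilde f_1,\tilde f_2)\|_{L^1}\lesssim|\Sigma|^{1/2}\|\cT(\tilde f_1,\tilde f_2)\|_{L^2}+L^{-1}(|X||Y|)^{1/2}\lesssim R^{1/2}L^{-1/6}(|X||Y|)^{1/2}.
\]
Summing over the pieces proves \eqref{eq_restricted}, and with it \textbf{Theorem \ref{thm_decay}}.\qed

\subsection{Proof of Proposition \ref{prop_L2}: fold singularities}
We work on the square centered at $(\xi_0,\eta_0)$ of side $20c\lambda$. A function $a$ is a \emph{symbol of size $M$} if $|\partial^\beta a|\lesssim_\beta M\lambda^{-|\beta|}$ for all $\beta$. A \emph{unit} is a symbol of size $1$ whose modulus is $\gtrsim1$.

\subsubsection{The phase}
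By stationarity, $|\xi|\sim|\eta|\sim\Lambda$ on the square, and $|\eta g''|\sim\lambda$. For small $c$, the equation $\xi+\eta g'(t)=0$ therefore has a unique solution $t=t(\xi,\eta)\in J$. It satisfies
\[
\vartheta(t)=\log|\xi/\eta|,\qquad\nabla t=\frac1{\vartheta'(t)}\Big(\frac1\xi,-\frac1\eta\Big),
\]
so $t$ is a symbol of size $1$. Let $\Phi:=\xi t+\eta g(t)$. The function $\lambda^{-1}(\xi s+\eta g(s)-\Phi)$ has bounded derivatives in $(s,\xi/\lambda,\eta/\lambda)$, and its second derivative in $s$ has modulus $\sim1$. The method of stationary phase gives
\[
m=\lambda^{-1/2}a\,e(\Phi),\qquad a\text{ a symbol of size }1 .
\]
Direct differentiation, using $\xi/\eta=-g'(t)$ and $g'\vartheta'=g''$, gives
\begin{equation}\label{eq_V}
\nabla\Phi=(t,g(t)),\qquad\Phi_{\xi\eta}=-\frac1V,\qquad V:=\eta\,\vartheta'(t),\qquad\nabla V=N(t),
\end{equation}
where
\begin{equation}\label{eq_N}
N:=(-q,\ \vartheta'-g'q),\qquad N'=-q'\,(1,g').
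\end{equation}
Note that $V/\lambda$ is a unit.

\subsubsection{Differences of the phase}
Fix $(u,v)\ne0$ with $|u|,|v|\le4c\lambda$. A star denotes evaluation at $(\xi+u,\eta+v)$, where $(\xi,\eta)$ now ranges over the concentric square of side $6c\lambda$. Put
\[
\Psi:=\Phi^*-\Phi,\qquad Z:=V^*-V,\qquad w:=|(u,v)|/\Lambda\lesssim c,
\]
\[
G:=\vartheta(t^*)-\vartheta(t)=\log(1+u/\xi)-\log(1+v/\eta),\qquad G_0:=G(\xi_0,\eta_0).
\]
For $|\beta|\ge1$ we have $|\partial^\beta G|\lesssim w\Lambda^{-|\beta|}\le\kappa w\lambda^{-|\beta|}$. In particular $G=G_0+O(c\kappa w)$. Moreover $t^*-t$ is a unit times $G/\kappa$. Hence $t^*-t$, and with it $\nabla\Psi$, is a symbol of size
\[
\delta_{u,v}:=|G_0|/\kappa+w .
\]
By \eqref{eq_V}, \eqref{eq_N} and \eqref{eq_q}, each of $Z_\xi$ and $Z_\eta$ is a unit times $\nu(t^*-t)$. Fix a constant $c_1$ with $c\ll c_1\ll1$, and distinguish two cases.
\begin{itemize}
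\item If $|G_0|\ge c_1\kappa w$, then $|t^*-t|\sim\delta_{u,v}$ throughout. Thus $|Z_\xi|\sim|Z_\eta|\sim\nu\delta_{u,v}$.
\item If $|G_0|<c_1\kappa w$, then $\delta_{u,v}\sim w$ and $|t^*-t|\lesssim c_1w$. Also $u/\xi-v/\eta=G+O(w^2)=O(c_1w)$, which forces $|v|\sim w\Lambda$. In
\[
Z=v\,\vartheta'(t^*)+\eta\,\big(\vartheta'(t^*)-\vartheta'(t)\big),
\]
the first term has modulus $\sim\lambda w$ and the second is $O(c_1\lambda w)$. Thus $|Z|\sim\lambda\delta_{u,v}\gtrsim\lambda\nu\delta_{u,v}$.
\end{itemize}
Let $M:=\sup|Z|+\lambda\nu\delta_{u,v}$. Then $Z$ is a symbol of size $M$, and its oscillation on the square is $O(\lambda\nu\delta_{u,v})$. If $\sup|Z|$ is much larger than $\lambda\nu\delta_{u,v}$, then $|Z|\sim M$ everywhere. Otherwise $M\sim\lambda\nu\delta_{u,v}$ and the two cases above apply. In either event,
\[
|Z|+\lambda\min(|Z_\xi|,|Z_\eta|)\gtrsim M .
\]
The same holds for $\lambda^2\Psi_{\xi\eta}=Z\lambda^2/(VV^*)$, which is a unit times $Z$. We rescale by $\lambda$ and apply \textbf{Lemma \ref{lem_fold}}. For every symbol $b$ of size $1$ supported in $\supp m$, the kernel $\lambda^{-1}b\,e(\Psi)$ defines an operator on $L^2(\R)$ of norm
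\begin{equation}\label{eq_opnorm}
\lesssim(1+\lambda\nu\delta_{u,v})^{-1/3}=(1+L\delta_{u,v}/\kappa)^{-1/3}.
\end{equation}

\subsubsection{Summation}
Expanding the square gives
\begin{equation}\label{eq_expand}
\nrm{\cT(f_1,f_2)}_{L^2}^2=\iint\Big(\iint H_1^{u,v}(\xi)H_2^{u,v}(\eta)\,(m^*\overline m)(\xi,\eta)\,d\xi\,d\eta\Big)\,du\,dv,
\end{equation}
where
\[
H_1^{u,v}(\xi):=\int F_1(\xi+u,y)\overline{F_1(\xi,y)}e(vy)\,dy,\qquad H_2^{u,v}(\eta):=\int F_2(x,\eta+v)\overline{F_2(x,\eta)}e(ux)\,dx .
\]
The inverse Fourier transform of $H_1^{u,v}$ is
\[
\check H_1^{u,v}(s)=\iint f_1(x+s,y)\overline{f_1(x,y)}\,e(vy-u(x+s))\,dx\,dy,
\]
and there is a symmetric formula for $\check H_2^{u,v}$. By Plancherel's theorem in $(u,v)$,
\begin{equation}\label{eq_planch}
\iint\big\|\ang{s/\delta}^{-1}\check H_j^{u,v}(s)\big\|_{L^2(ds)}^2\,du\,dv=\cE_j(\delta)^2 .
\end{equation}

Let $\delta\ge\max(\delta_{u,v},1/\lambda)$. Since $m^*\overline m=\lambda^{-1}a^*\overline a\,e(\Psi)$ and $\nabla\Psi$ is a symbol of size $\delta$, we have
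\[
(1+\delta^{-1}\partial_\xi)(1+\delta^{-1}\partial_\eta)(m^*\overline m)=\lambda^{-1}b\,e(\Psi)
\]
with a symbol $b$ of size $1$. Write $H_j^{u,v}=(1-\delta^{-1}\partial)\big[(1-\delta^{-1}\partial)^{-1}H_j^{u,v}\big]$ and integrate by parts. By \eqref{eq_opnorm}, the inner integral in \eqref{eq_expand} is
\[
\lesssim(1+L\delta_{u,v}/\kappa)^{-1/3}\prod_{j=1,2}\big\|\ang{s/\delta}^{-1}\check H_j^{u,v}(s)\big\|_{L^2(ds)} .
\]
Take $\delta=\underline\delta$ on the set where $\delta_{u,v}\le\underline\delta$, and $\delta=2^i\underline\delta$ on the set where $2^{i-1}\underline\delta<\delta_{u,v}\le2^i\underline\delta$. The Cauchy--Schwarz inequality and \eqref{eq_planch} complete the proof.\qed

\subsection{Proof of Proposition \ref{prop_inc}: high and low frequencies}
By Plancherel's theorem, the integral in question equals
\[
\int_{\R^2}\widehat{w_1}(\zeta)\,\overline{\widehat{w_2}(\zeta)}\Big(\int_Je\big(t\zeta_1-g(t)\zeta_2\big)\,dt\Big)\,d\zeta .
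\]
By van der Corput's lemma, the inner integral is $O((1+\kappa|\zeta|)^{-1/2})$.

Let $\varphi_i$ be an $L^1$-normalized Schwartz function at scale $\delta_i$ with $\widehat{\varphi_i}=1$ on $[-1/\delta_i,1/\delta_i]$. The convolution of a fiber of $w_j$ with $\varphi_i$ has $L^1$ norm $O(1)$ and $L^\infty$ norm $O(\mu_{j,i}/\delta_i)$. Hence
\[
\int_{|\zeta|\le1/\delta_i}|\widehat{w_1}|^2\lesssim\frac{\mu_{1,i}|Y|}{\delta_i},\qquad\int_{|\zeta|\le1/\delta_i}|\widehat{w_2}|^2\lesssim\frac{\mu_{2,i}|X|}{\delta_i}.
\]
For $i=k$ the same bounds hold for the integrals over all of $\R^2$.

For $1\le i\le k$, the annulus $1/\delta_{i-1}<|\zeta|\le1/\delta_i$ therefore contributes
\[
\lesssim R^{-(i-1)/2}\,\frac{(\mu_{1,i}\mu_{2,i}|X||Y|)^{1/2}}{\delta_i}=\frac{(R|X||Y|)^{1/2}}{\kappa}\big(R^i\mu_{1,i}\mu_{2,i}\big)^{1/2}.
\]
The regions $|\zeta|\le1/\delta_0$ and $|\zeta|>1/\delta_k$ obey the same bound, with $i=0$ and $i=k$ respectively.\qed

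\section{Smoothing inequalities for averaging operators}

\subsection{Rescaling near a point of finite height}\label{sec_rescale}
Suppose that $h(t_0)<\infty$. By translations we may assume $t_0=0$ and $\gamma(0)=0$. Let $a_j:=\ord\gamma_j\ge1$. For small $r>0$, put
\[
\Gamma_j(u):=r^{-a_j}\gamma_j(ru),\qquad\kappa:=r^{1+\ord\vartheta'},\qquad\omega:=r^{\,h(0)-(a_1+a_2)/2}.
\]
Since $\ord\cW<\infty$, the order of $\vartheta'$ is finite. It is at least $-1$, because $\vartheta'$ is a logarithmic derivative. Thus $0<\kappa\le1$.

\begin{lemma}\label{lem_rescale}
There are intervals $J'\subset J$ such that the following holds uniformly for small $r$. The curve $\Gamma|_{[1/8,8]}$ contains a $(\kappa,\omega)$-regular graph $(s,g(s))$, $s\in J$, and $\Gamma_1([1/2,2])\subseteq J'$.
\end{lemma}

\begin{proof}
Let $\varphi$ be a smooth function divided by a power of $t$, with $\ord\varphi=l<\infty$. As $r\to0$, the function $r^{-l}\varphi(ru)$ converges in $C^\infty([1/8,8])$ to a nonzero multiple of $u^l$. In particular $\Gamma_j\to c_ju^{a_j}$ with $c_j\ne0$. So $s=\Gamma_1(u)$ is a change of variables with uniform bounds, and we may take $J=c_1[4^{-a_1},4^{a_1}]$ and $J'=c_1[3^{-a_1},3^{a_1}]$.

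Now $g'=\Gamma_2'/\Gamma_1'$ has exact size $1$, and $g''=g'\,r\vartheta'(ru)/\Gamma_1'$ has exact size $\kappa$. The determinant of \textbf{Definition \ref{def_height}} for the graph equals $r^{6-a_1-a_2}\cW(ru)/(\Gamma_1')^6$. It has exact size $\omega$, because
\[
6-a_1-a_2+\ord\cW=h(0)-(a_1+a_2)/2 .\qedhere
\]
\end{proof}

Since $\omega\lesssim1$ by \eqref{eq_q}, the numbers $h_j$ defined by $r^{h_j}=r^{a_j}\omega$ satisfy
\begin{equation}\label{eq_hj}
h_j\ge a_j\ge1,\qquad h_1+h_2=2h(0).
\end{equation}

\subsection{Proof of Theorem \ref{thm_main}(a)}
The hypothesis forces $h<\infty$. By compactness and a partition of unity, we may assume that $\rho$ is supported in a small neighborhood of one point $t_0=0$, normalized as above, with $2\varepsilon h(0)\le1$. The side $t<0$ is handled by reflection, so we consider only $t>0$. There we write $\rho=\sum_r\rho_r$, where $r$ runs over small dyadic numbers, $\rho_r(t)=\rho(t)\beta(t/r)$, and $\beta$ is a fixed smooth function supported in $[1/2,2]$. Choose $\sigma\in(2\varepsilon,1/6)$.

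Decompose $f_j=\sum_{i\ge0}f_{j,i}$ orthogonally, according to whether the $j$-th frequency variable has modulus less than $2$ (for $i=0$) or in $[2^i,2^{i+1})$. The dilation $(x,y)\mapsto(r^{a_1}x,r^{a_2}y)$ preserves $L^2\times L^2\to L^1$ norms. It turns $\cA_{\gamma,\rho_r}$ into $r$ times an average along the graph of \textbf{Lemma \ref{lem_rescale}}, with a weight that is bounded in $C^1$. It multiplies the $j$-th frequency by $r^{a_j}$. Hence \textbf{Theorem \ref{thm_decay}} and the trivial bound give
\[
\nrm{\cA_{\gamma,\rho_r}(f_{1,i},f_{2,i'})}_{L^1}\lesssim r\,(1+2^ir^{h_1})^{-\sigma/2}(1+2^{i'}r^{h_2})^{-\sigma/2}\nrm{f_{1,i}}_{L^2}\nrm{f_{2,i'}}_{L^2}.
\]
Put $b_{j,i}:=2^{-\varepsilon i}\nrm{f_{j,i}}_{L^2}$ and $k(z):=z^{\varepsilon}(1+z)^{-\sigma/2}$. By \eqref{eq_hj},
\[
\sum_r\nrm{\cA_{\gamma,\rho_r}(f_1,f_2)}_{L^1}\lesssim\sum_rr^{1-2\varepsilon h(0)}\prod_{j=1,2}\Big(\sum_ik(2^ir^{h_j})\,b_{j,i}\Big).
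\]
Here $r^{1-2\varepsilon h(0)}\le1$. Since $0<\varepsilon<\sigma/2$ and $h_j>0$, the matrix $k(2^ir^{h_j})$ has bounded row and column sums. By the Cauchy--Schwarz inequality and Schur's test, the right-hand side is
\[
\lesssim\nrm{b_1}_{\ell^2}\nrm{b_2}_{\ell^2}\sim\nrm{f_1}_{H^{(-\varepsilon,0)}}\nrm{f_2}_{H^{(0,-\varepsilon)}}.\qed
\]

\section{Resonance obstructions}
If \eqref{eq_smooth} holds for some $\varepsilon$, then it holds for all smaller ones. In disproving it we may therefore assume $0<\varepsilon<1/2$. Other branches of the curve could cancel the contribution of a resonant arc. We rule this out by averaging over the frequency.

\begin{lemma}\label{lem_test}
\begin{enumerate}
\item[(i)] Let $\mu$ be a finite positive measure, and let $\Theta$ be a real function that varies by $O(1/\Lambda_0)$ on a set $U$. Then
\[
\frac1{\Lambda_0}\int_{-\Lambda_0}^{\Lambda_0}\Big|\int e(\Lambda\Theta)\,d\mu\Big|\,d\Lambda\gtrsim\mu(U).
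\]
\item[(ii)] Let $f=e(\Lambda\varphi)\1_U$, where $U$ is a bounded interval on which $\varphi'$ is monotone and $|\varphi'|\gtrsim1$. Then
\[
\int|\xi|^{-2\varepsilon}|\widehat f(\xi)|^2d\xi\lesssim|\Lambda|^{-2\varepsilon}|U|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) After splitting $U$ into $O(1)$ parts, we may assume $|\Theta-\Theta_0|\le1/(4\Lambda_0)$ on $U$. Integrate $\int e(\Lambda\Theta)\,d\mu$ against $\Lambda_0^{-1}(1-|\Lambda|/\Lambda_0)_+\,e(-\Lambda\Theta_0)$, and use the positivity of the Fej\'er kernel.

(ii) For $|\xi|\le c|\Lambda|$, van der Corput's lemma and the trivial bound give $|\widehat f(\xi)|^2\lesssim|U|/|\Lambda|$. For the remaining $\xi$, use Plancherel's theorem.
\end{proof}

\subsection{Proof of Theorem \ref{thm_main}(b): finite height}
Assume \eqref{eq_smooth}. Every point of finite height has points of height $5$ nearby, so we may assume $5\le h(t_0)<\infty$. We use the notation of \textsc{Section \ref{sec_rescale}}. After dilation, \eqref{eq_smooth} implies
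\begin{equation}\label{eq_dilated}
r\nrm{\cA_{\Gamma,\rho(r\cdot)}(f_1,f_2)}_{L^1}\lesssim r^{(a_1+a_2)\varepsilon}\,\big\||\xi|^{-\varepsilon}\widehat{f_1}\big\|_{L^2}\big\||\eta|^{-\varepsilon}\widehat{f_2}\big\|_{L^2}.
\end{equation}
The weight $\rho(r\cdot)$ is non-negative, and it is $\gtrsim1$ along the regular graph $(s,g(s))$. Below, $\vartheta$, $q$ and $N$ refer to this graph.

\emph{The phases.} Let $s_0$ be the center of $J$, and let $(B,A):=N(s_0)=O(1)$, with $N$ as in \eqref{eq_N}. The function $S(s):=\vartheta(s)-As+Bg(s)$ satisfies
\[
S'(s_0)=0,\qquad S''=g''\,\big(q-q(s_0)\big)=O(\kappa\nu).
\]
Hence $g'(s)e^{Bg(s)}=be^{As}+O(\kappa\nu)$ on $J$, for a constant $b$ with $|b|\sim1$. Put
\[
\varphi_1(x,y):=-bE_A(x)e^{By},\qquad\varphi_2(x,y):=e^{Ax}E_B(y).
\]
For bounded $(x,y)$ we obtain
\begin{equation}\label{eq_res}
\partial_s\big[\varphi_1(x+s,y)+\varphi_2(x,y+g(s))\big]=e^{Ax+By}\big(g'(s)e^{Bg(s)}-be^{As}\big)=O(\kappa\nu).
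\end{equation}

\emph{The slabs.} Let $z(x,y):=x+y/g'(s_0)$. For a small constant $c$ and a large constant $C$, define
\[
\Omega_1:=\{|z-s_0|\le c\kappa,\ |y|\le1\},\qquad\Omega_2:=\{|z-g(s_0)/g'(s_0)|\le C\kappa,\ |x|\le1\},
\]
and let $f_j^\Lambda:=e(\Lambda\varphi_j)\1_{\Omega_j}$. For $|x|,|y|\le c$, the set of $s$ with $(x+s,y)\in\Omega_1$ is an interval $U\subset J$ of length $2c\kappa$. Since $g(s)=g(s_0)+g'(s_0)(s-s_0)+O(\kappa)$, we also have $(x,y+g(s))\in\Omega_2$ for all $s\in U$.

By \eqref{eq_res}, the total phase varies by $O(\kappa^2\nu)=O(\omega)$ on $U$. Apply \textbf{Lemma \ref{lem_test}}(i) for each such $(x,y)$, with $\Lambda_0=1/\omega$. This gives
\[
\omega\int_{|\Lambda|\le1/\omega}\nrm{\cA_{\Gamma,\rho(r\cdot)}(f_1^\Lambda,f_2^\Lambda)}_{L^1}\,d\Lambda\gtrsim\kappa .
\]
On the other hand, \textbf{Lemma \ref{lem_test}}(ii), applied to each fiber, shows that both norms on the right of \eqref{eq_dilated} are $O(|\Lambda|^{-\varepsilon}\kappa^{1/2})$. Averaging \eqref{eq_dilated} over $\Lambda$ and using $2\varepsilon<1$, we get
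\[
r\kappa\lesssim r^{(a_1+a_2)\varepsilon}\omega^{2\varepsilon}\kappa=r^{2\varepsilon h(t_0)}\kappa .
\]
Letting $r\to0$ yields $2\varepsilon h(t_0)\le1$.\qed

\subsection{Proof of Theorem \ref{thm_main}(b) and Theorem \ref{thm_reg}(a): infinite height}

\begin{lemma}\label{lem_flat}
We have $h(t_0)=\infty$ if and only if $F\circ\gamma$ is flat at $t_0$ for some $F$ as in \eqref{eq_exc}.
\end{lemma}

\begin{proof}
The second condition says that, as formal series at $t_0$,
\begin{equation}\label{eq_formal}
a\gamma_1'e^{A\gamma_1}+b\gamma_2'e^{B\gamma_2}=0\qquad\text{for some }A,B\text{ and }(a,b)\ne(0,0).
\end{equation}
Both conditions hold if $\gamma_1'$ or $\gamma_2'$ is flat, so assume that neither is. Taking logarithmic derivatives, \eqref{eq_formal} holds for given $A,B$ and some $(a,b)$ if and only if $\vartheta'=A\gamma_1'-B\gamma_2'$ formally.

The Wronskian $\cW$ vanishes formally if and only if the Laurent series $\gamma_1',\gamma_2',\vartheta'$ are linearly dependent over $\R$. A linear relation that involves $\vartheta'$ has the form just described. A relation that does not is \eqref{eq_formal} with $A=B=0$.
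\end{proof}

Now let $h(t_0)=\infty$ and assume \eqref{eq_smooth}. By symmetry we may take $a\ne0$ in \eqref{eq_formal}. Put
\[
\varphi_1:=aE_A(x)e^{By},\qquad\varphi_2:=be^{Ax}E_B(y),\qquad f_j^\Lambda:=e(\Lambda\varphi_j)\1_Q,
\]
where $Q$ is a large square. For every $M$ and $(x,y)\in[0,1]^2$, the total phase varies by $O_M(r^M)$ on $|t-t_0|\le r$. Use \textbf{Lemma \ref{lem_test}}(i) with $\Lambda_0=r^{-M}$, part (ii) for $f_1^\Lambda$, and the $L^2$ norm for $f_2^\Lambda$. This gives $r\lesssim_M r^{M\varepsilon}$, which is false for $M>1/\varepsilon$ and small $r$.

This completes the proof of \textbf{Theorem \ref{thm_main}}, and \textbf{Corollary \ref{cor_sharp}} is immediate. \textbf{Theorem \ref{thm_reg}}(a) follows from \textbf{Theorem \ref{thm_main}} and \textbf{Lemma \ref{lem_flat}}, since $h<\infty$ whenever $h(t)<\infty$ for all $t\in\supp\rho$.\qed

\subsection{Proof of Theorem \ref{thm_reg}(b): an arithmetic obstruction}
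Let $\psi$ be a smooth real $1$-periodic function with $\psi(t)=t$ on $[0,1/2]$. Put $N_i:=2^{2^i}$ and
\[
\ell(t):=t+\sum_{i\ge i_0}N_i^{-k-1}\psi(N_it),\qquad g:=e^{\ell}.
\]
Then $g\in C^k$. For large $i_0$ we have $1/2\le\ell'\le2$ and $|\ell''|\le1/10$, so $g',g''>0$.

\emph{The order of contact is bounded.} Suppose that $F(\gamma(t))=O(|t-t_0|^M)$ with $M\ge2$. Then $b\ne0$. By the implicit function theorem, $\ell=\ell_0+O(|t-t_0|^M)$ near $t_0$, with $\ell_0$ smooth.

Choose an integer $p\ne0$ with $\widehat\psi(p)\ne0$, and choose $\beta\in C^\infty_c(\R)$ with $\int\beta=1$. Integrate $\ell-\ell_0$ against
\[
r^{-1}\beta\big((t-t_0)/r\big)\,e(-pN_it),\qquad r:=N_i^{-1/4}.
\]
The function $t-\ell_0$ and the terms of index less than $i$ have $l$-th derivatives $O_l(N_i^{l/2})$. Their contribution therefore decays faster than any power of $N_i$. The term of index $i$ contributes $N_i^{-k-1}(\widehat\psi(p)+o(1))$, and the later terms contribute $O(N_i^{-2k-2})$. Hence $N_i^{-k-1}\lesssim N_i^{-M/4}$ for all large $i$, so $M\le4k+4$.

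\emph{Smoothing fails.} Let $U_n$ be the set of $t\in[0,1]$ such that the fractional part of $N_it$ lies in $[0,1/4]$ for all $i_0\le i\le n$. Then $|U_n|\ge4^{-n}$, and
\[
\ell(x+t)=\ell(x)+\ell(t)+O(N_{n+1}^{-1}),\qquad x,t\in U_n .
\]
Put $\varphi_1:=g(x)$, $\varphi_2:=-y\,g(x)$ and $f_j^\Lambda:=e(\Lambda\varphi_j)\1_Q$, with $Q$ a large square. For $x,t\in U_n$,
\[
\varphi_1(x+t,y)+\varphi_2(x,y+g(t))=-y\,g(x)+O(N_{n+1}^{-1}).
\]
Apply \textbf{Lemma \ref{lem_test}} for $(x,y)\in U_n\times[0,1]$, with $\Lambda_0=N_{n+1}$. Then \eqref{eq_smooth} would give $16^{-n}\lesssim N_{n+1}^{-\varepsilon}$, which fails for large $n$.\qed

\appendix
\section{Oscillatory integral operators with folds}
We use H\"ormander's estimate \cite{Ho} in the following form. Let $b$ be smooth and supported in a bounded square on which $\psi_{xy}=Mk$, where $M\geq1$, $|k|\gtrsim1$, and $k,b$ have bounded derivatives. Then the kernel $b\,e(\psi)$ defines an operator on $L^2(\R)$ of norm $O(M^{-1/2})$. Only $\psi_{xy}$ matters, since functions of a single variable may be subtracted from $\psi$. The next lemma is also classical \cite{PaS,PS}; we include the proof to make its uniformity clear.

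\begin{lemma}\label{lem_fold}
Let $\psi$ be real and smooth on a fixed square, and let $b$ be supported in a smaller concentric square. Suppose that $\psi_{xy}=Mk$ with $M>0$, that $k$ and $b$ have bounded derivatives of all orders, and that
\[
|k|+\min(|k_x|,|k_y|)\gtrsim1 .
\]
Then the kernel $b\,e(\psi)$ defines an operator on $L^2(\R)$ of norm $O((1+M)^{-1/3})$.
\end{lemma}

\begin{proof}
Assume $M\ge1$, and localize to $O(1)$ small squares. On those where $|k|\gtrsim1$, apply H\"ormander's estimate. On the others we have $|k_x|\sim|k_y|\sim1$, and we decompose the kernel smoothly according to the size of $k$.

The part where $|k|\lesssim M^{-1/3}$ has norm $O(M^{-1/3})$ by Schur's test. For dyadic $\theta\ge M^{-1/3}$, cut the part where $|k|\sim\theta$ smoothly along a grid of squares whose side is a small multiple of $\theta$. Each row and each column of the grid contains $O(1)$ squares that meet this part. So its norm is bounded by a constant times the largest norm of a single piece. After rescaling by $\theta$, H\"ormander's estimate bounds that norm by $O(\theta(M\theta^3)^{-1/2})=O((M\theta)^{-1/2})$. The sum over $\theta$ is $O(M^{-1/3})$.
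\end{proof}

\end{document}
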